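\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\M}{\mathcal M}
\newcommand{\ve}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]

\title{The Fraenkel--Norbury family of steady vortex rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A uniform vortex ring is an axisymmetric travelling solution of the Euler equations whose vorticity is proportional to the distance from the axis inside a bounded core, and vanishes outside. Two families of such rings were constructed by perturbation in the early 1970s: the thin rings of Fraenkel, and the rings of Norbury near Hill's spherical vortex. They have been expected ever since to be the two ends of one continuous family. We prove that they are. On the way we show that the core of every uniform vortex ring other than Hill's is a single smooth solid torus, that the flux parameter is a proper function on the space of these rings, and that the ring is unique when this parameter is large. No variational characterization and no closeness to a known solution is assumed.
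\end{abstract}

\maketitle

\section{Introduction}

\subsection{Some steady vortex rings in $\R^3$}

Our subject is the set of all solutions of the free boundary problem
\begin{equation}\label{ring}
-\Big(\psi_{rr}-\frac1r\psi_r+\psi_{zz}\Big)=r^2\one_A,\qquad A=\Big\{\psi>\frac W2r^2+k\Big\},
\end{equation}
in the half plane $\Pi=\{(r,z):r>0\}$. A solution describes an axisymmetric flow of an ideal fluid, with Stokes stream function $\psi$ and vorticity $r\one_A$, which travels along the $z$ axis with speed $W>0$. The number $k\ge0$ is the flux constant. The solid obtained by rotating $A$ about the axis is the core.

It is convenient to regard $v=\psi/r^2$ as a function of $x=(x_1,\dots,x_4,z)\in\R^5$, with $r^2=x_1^2+\dots+x_4^2$, as in \cite{Ni,AF1}. Equation \eqref{ring} then reads $-\Delta v=\one_\Omega$, where $\Omega\subset\R^5$ is the $O(4)$-invariant set with cross-section $A$. The fluid is at rest at infinity, so $v$ is the Newtonian potential of $\Omega$.

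\begin{definition}
A \emph{ring} is a triple $(\Omega,W,k)$, where $W>0$, $k\ge0$, and $\Omega\subset\R^5$ is a nonempty, bounded, $O(4)$-invariant open set such that
\begin{equation}\label{deftau}
\Omega=\{\tau>0\},\qquad \tau:=v-\frac W2-\frac k{r^2},\qquad v(x):=\frac1{8\pi^2}\int_\Omega\frac{dy}{|x-y|^3}.
\end{equation}
\end{definition}

A ring can be translated in $z$, and it can be rescaled to $(t\Omega,t^2W,t^4k)$. Neither operation changes the \emph{flux parameter}
\[
\kappa:=k/W^2 .
\]

One ring is explicit. It is Hill's spherical vortex \cite{Hill}, for which $\Omega=B_R$, $W=2R^2/15$ and $k=0$. Amick and Fraenkel \cite{AF1} proved that it is the only ring with $\kappa=0$. Norbury \cite{N1} perturbed it into rings with small $\kappa>0$, whose cores are nearly balls with a narrow hole along the axis. At the other extreme, Fraenkel \cite{F1} constructed the thin rings of Helmholtz and Kelvin, for which $A$ is nearly a small disc and $\kappa$ is large.

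It has been expected since these works that the two constructions give the two ends of one continuous family. Norbury \cite{N2} computed such a family numerically, and it has become a standard model of vortex rings in fluid mechanics. The rigorous results are more limited. Variational methods give rings for all values of the parameters \cite{FB,Ni,FT,AS}, but give no continuous dependence on them. The closest result is due to Amick and Turner \cite{AT}, who showed that Norbury's local branch belongs to an unbounded connected set of solutions. Their theorem leaves open whether $\kappa$ is unbounded on this set, whether the cores remain connected, and whether the set contains any thin ring. Uniqueness is known near Hill's vortex \cite{AF2}, and for families whose cores are assumed to shrink to a circle \cite{C1,C2}. To our knowledge the existence of a family joining the two ends has remained open. We prove it here.

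We begin with the shape of an arbitrary ring.

\begin{theorem}\label{shape}
The cross-section of a ring with $k>0$ has, after a translation in $z$, the form
\[
A=\{r_-<r<r_+,\ |z|<h(r)\},\qquad r_->0,\quad h>0 .
\]
It is bounded by a $C^\infty$ Jordan curve on which $\nabla\tau\ne0$, and $\Omega\subset B_{r_+}$.
\end{theorem}

Thus the core is one solid torus, and there is no stagnation point on its boundary. Let $\M$ be the set of rings with $k>0$ which are even in $z$ and scaled so that $r_-+r_+=2$. We write
\[
r_\pm=1\pm\ve,\qquad 0<\ve<1,
\]
and we measure the distance between two rings by $|\Omega\triangle\Omega'|+|W-W'|+|k-k'|$. Hill's vortex, in the same scale, is $\mathcal H=(B_2,\frac8{15},0)$.

\begin{theorem}\label{unique}
There is $\kappa_0$ such that each value $\kappa>\kappa_0$ is taken by exactly one ring in $\M$. As $\kappa\to\infty$, we have $\ve\to0$ and $\kappa\,\ve^2\log\frac1\ve\to6$, and the cross-section is asymptotic to the disc with center $(1,0)$ and radius $\ve$.
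\end{theorem}

In particular every ring with large flux parameter is one of Fraenkel's. Next we show that rings can degenerate only when $\kappa$ tends to $0$ or to $\infty$.

\begin{theorem}\label{proper}
The map $\kappa\colon\M\to(0,\infty)$ is proper. Every sequence in $\M$ along which $\kappa\to0$ converges to $\mathcal H$.
\end{theorem}

Suppose now that we continue the branch of thin rings. By Theorem \ref{shape} it meets no singular core, and by Theorem \ref{unique} it cannot come back to $\kappa=\infty$. Theorem \ref{proper} leaves only one place for it to go. This gives our main result.

\begin{theorem}\label{main}
There is a continuous path $\gamma\colon(0,1]\to\M\cup\{\mathcal H\}$ such that $\gamma(1)=\mathcal H$, $\gamma(t)\in\M$ for $t<1$, and $\kappa(\gamma(t))\to\infty$ as $t\to0$. In other words, Fraenkel's thin rings can be deformed into Hill's vortex through rings whose cores are smooth solid tori. Along this path $\kappa$ takes every value in $(0,\infty)$, and Norbury's parameter $\alpha=(\operatorname{area}(A)/\pi)^{1/2}$ takes every value in $(0,\sqrt2)$.
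\end{theorem}

By \cite{AF2}, for fixed $W$ and small $k>0$, Norbury's ring is the only even one in a fixed neighborhood of Hill's vortex in the energy norm $\|\nabla v\|_{L^2(\R^5)}$. Theorem \ref{proper} removes the restriction to a neighborhood. So the ring is unique for small $\kappa$ too, and $\gamma$ arrives at $\mathcal H$ along Norbury's branch. We do not prove uniqueness for intermediate values of $\kappa$.

The strategy comes from the classification of four end solutions of the planar Allen--Cahn equation by Kowalczyk, Liu and Pacard \cite{KLP1,KLP2}. In \cite{KLP2} they use balancing formulas to show that \emph{every} solution with a small angle between its ends lies in the range of a known perturbative construction, and is therefore unique. Properness of the angle map then joins these solutions to the saddle solution. Here $\kappa$ plays the part of the angle, thin rings that of the solutions with almost parallel ends, and Hill's vortex that of the saddle solution. Four end solutions are known to be nondegenerate, while rings are not. We compensate for this by analytic continuation, as Gui, Liu and Wei \cite{GLW} did for the Allen--Cahn equation in $\R^3$.

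The proofs are arranged as follows. In Section \ref{prelim} we show that every ring is oblate: on each sphere of $\R^5$ centered at the origin, $\tau$ increases from the poles to the equator. We then derive the balancing formulas, in which oblateness gives a sign to the terms that are otherwise hard to estimate. In Section \ref{cores} we prove Theorem \ref{shape} by showing that an inner and an outer part of the core cannot both be balanced. Section \ref{profile} describes the limits of sequences of rings. In particular, a core of small volume must have a nearly circular cross-section. In Section \ref{last} we prove uniqueness of nearly circular cores and deduce the remaining theorems.

\section{Preliminaries}\label{prelim}

The potential of a bounded set belongs to $W^{2,p}_{loc}$ for all $p<\infty$, hence to $C^{1,\mu}_{loc}$ for all $\mu<1$. Since $r^{-2}$ is harmonic off the axis, $-\Delta\tau=\one_\Omega$ in $\{r>0\}$. If $k>0$, then $\overline\Omega$ does not meet the axis.

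\subsection{Symmetry and monotonicity of rings}

The first lemma is known \cite{AF1,AF2,F2}. We include its proof because we need it in three different settings.

\begin{lemma}\label{planes}
Let $\Omega\subset\R^n$, $n\ge2$, be a nonempty bounded open set with Newtonian potential $v$, and let $e$ be a unit vector. Suppose that $\Omega=\{v>g\}$, where $g\colon\R^n\to(-\infty,\infty]$ is constant on each line parallel to $e$. Then $v$ is symmetric about a hyperplane $\{x\cdot e=c_*\}$, and $\partial_ev<0$ in $\{x\cdot e>c_*\}$. If $g$ is constant, then $\Omega$ is a ball.
\end{lemma}

\begin{proof}
Let $N$ be the fundamental solution of $-\Delta$, let $H_c=\{x\cdot e>c\}$, and let $x^c$ be the reflection of $x$ in $\partial H_c$. For $x\in H_c$,
\[
d_c(x):=v(x^c)-v(x)=\int_{H_c}\big(N(x-y)-N(x^c-y)\big)\big(\one_\Omega(y^c)-\one_\Omega(y)\big)\,dy,
\]
and the kernel is positive. Hence the following are equivalent: the reflection of $\Omega\cap H_c$ lies in $\Omega$; $d_c\ge0$ in $H_c$; $d_c\ge0$ in $\Omega\cap H_c$. This condition is closed in $c$. It holds for large $c$ and fails for very negative $c$.

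If it holds and $d_c\not\equiv0$, then $d_c>0$ in $H_c$, and $\partial_ev<0$ on $\partial H_c$ by Hopf's lemma. The quotient $d_c(x)/(x\cdot e-c)$, which extends continuously to all $(x,c)$, is then positive on $\overline\Omega\cap\overline H_c$. So the condition persists for nearby $c$.

Let $[c_*,\infty)$ be the largest half line on which the condition holds. Then $d_{c_*}\equiv0$. For $c>c_*$ we have $d_c\not\equiv0$, because a bounded set cannot have two parallel planes of symmetry. This proves the first assertion. If $g$ is constant, it applies to every $e$, so $v$ is radial and strictly decreasing about the barycenter of $\Omega$.
\end{proof}

From now on all rings are translated so that $v$ is even in $z$ and $v_z<0$ for $z>0$. Thus $A=\{|z|<h(r)\}$ for some function $h\ge0$.

\begin{lemma}\label{oblate}
On each sphere $\partial B_\rho\subset\R^5$, $\tau$ is a nonincreasing function of $|z|$.
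\end{lemma}

\begin{proof}
Let $Q=\{x_1>0,\ z>0\}$. For $M\ge0$ consider the Killing field
\[
X_M=z\,\partial_{x_1}-(x_1+M)\,\partial_z .
\]
Let $S$ be the closed set of those $M\ge0$ for which $X_Mv\ge0$ on $\overline\Omega\cap Q$. The function $-v_z$ is positive and superharmonic in $\{z>0\}$, so $-v_z\ge cz$ on bounded subsets of this half space. Hence $S$ contains all large $M$.

Let $M\in S$. Since $\tau_z<0$ in $Q$, the set $\{\tau=0\}\cap Q=\partial\Omega\cap Q$ is a $C^1$ hypersurface. On it we have $X_M\tau=X_Mv+2kzx_1r^{-4}\ge0$. Therefore, in the sense of distributions in $Q$,
\[
-\Delta(X_Mv)=X_M\one_\Omega=\frac{X_M\tau}{|\nabla\tau|}\,dS_{\partial\Omega}\ge0 .
\]
The continuous function $X_Mv$ vanishes at infinity and on $\{z=0\}$, and it equals $-Mv_z$ on $\{x_1=0\}$. So $X_Mv\ge0$ in all of $Q$.

Suppose also that $M>0$. Choose $\ell$ with $\Omega\subset B_{\ell/2}$. The harmonic function
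\[
\sinh\frac{\pi(\ell-x_1)}{\ell}\,\sin\frac{\pi z}{2\ell}\,\prod_{j=2}^4\cos\frac{\pi x_j}{2\ell}
\]
vanishes on all faces of the box $(0,\ell)\times(-\ell,\ell)^3\times(0,2\ell)$ except the face $x_1=0$, where it is at most $Cz$. A small multiple of it therefore lies below $X_Mv$ in the box. It follows that $X_Mv\ge c'z$ on $\overline\Omega\cap Q$, with $c'>0$. For $0<M'<M$,
\[
X_{M'}v=\theta X_Mv+(1-\theta)\,z\,\partial_{x_1}v,\qquad \theta=\frac{x_1+M'}{x_1+M}\in\Big[\frac{M'}M,1\Big].
\]
Hence $M'\in S$ when $M'$ is close to $M$.

We conclude that $\min S=0$. Thus $X_0\tau\ge X_0v\ge0$ in $Q$, which is the assertion.
\end{proof}

The two lemmas together give
\begin{equation}\label{segment}
(r,z)\in A\quad\Longrightarrow\quad\{(s,t):s\ge r,\ s^2+t^2\le r^2+z^2\}\subset A .
\end{equation}
In particular $r^2+h(r)^2$ is nondecreasing on $\{h>0\}$.

\subsection{The balancing formulas}

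In this subsection $k>0$. We write $(r,z)$ and $(s,t)$ for the meridian coordinates of $x$ and $y$, and $\langle\cdot\rangle_E$ for the mean over a set $E\subset\R^5$. Let
\[
\mathcal D=x\cdot\nabla+\frac32,\qquad q(r)=\frac{3W}4-\frac k{2r^2},\qquad c_0=\frac3{16\pi^2}.
\]
The function $q$ is increasing, and $\mathcal D\tau=\mathcal Dv-q$. The potential $v_E$ of a bounded set $E$ satisfies
\begin{equation}\label{kernel}
\mathcal Dv_E(x)=c_0\int_E\frac{|y|^2-|x|^2}{|x-y|^5}\,dy .
\end{equation}
This kernel is locally integrable and antisymmetric, so $\int_E\mathcal Dv_E=0$.

\begin{lemma}[Balancing formulas]
If $E$ is a nonempty union of components of $\Omega$, then
\begin{equation}\label{B1}
\langle q\rangle_E=\tfrac72\langle\tau\rangle_E+\langle\mathcal Dv_{\Omega\setminus E}\rangle_E .
\end{equation}
Moreover, with $m=\langle|x|^2\rangle_\Omega$ and $j\in\{0,2\}$,
\begin{gather}
\langle v\rangle_\Omega\le2W,\label{B2}\\
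\int_\Omega r^j\tau=c_0\iint_{\Omega\times\Omega}\frac{(r^jz-s^jt)(z-t)}{|x-y|^5}\,dx\,dy,\label{B3}\\
\int_\Omega(11|x|^2-7m)\,\tau\ge c_0\iint_{\Omega\times\Omega}\frac{(|x|^2-|y|^2)^2}{|x-y|^5}\,dx\,dy.\label{B4}
\end{gather}
\end{lemma}

\begin{proof}
The function $\tau\one_E$ is Lipschitz and compactly supported. For a polynomial $g$, integration by parts gives
\begin{equation}\label{parts}
\int_Eg\,(q-\mathcal Dv)=\int_E\big(x\cdot\nabla g+\tfrac72g\big)\tau .
\end{equation}
The choice $g=1$ gives \eqref{B1}. For $E=\Omega$ it reads $k\langle r^{-2}\rangle_\Omega=\frac32W-7\langle\tau\rangle_\Omega$. Hence $\langle v\rangle_\Omega=2W-6\langle\tau\rangle_\Omega$, which implies \eqref{B2}.

Next, $\int_\Omega r^j\tau=-\int_\Omega r^jzv_z$ and $v_z=-2c_0\int_\Omega(z-t)|x-y|^{-5}dy$. Symmetrizing in $x$ and $y$ gives \eqref{B3}.

Finally, take $E=\Omega$ and $g=|x|^2-m$ in \eqref{parts}, and symmetrize using \eqref{kernel}. We find that the left side of \eqref{B4} minus its right side equals $2\int_\Omega gq$. The mean of $g$ over the segment $|z|<h(r)$ is $\frac23r^2+\frac13(r^2+h(r)^2)-m$, which increases with $r$. Since $q$ also increases and $\int_\Omega g=0$, Chebyshev's inequality gives $\int_\Omega gq\ge0$.
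\end{proof}

We record the form that these kernels take in the meridian plane. Put
\[
d^2=(r-s)^2+(z-t)^2,\qquad \sigma^2=d^2/(rs).
\]
Then $|x-y|^2=rs(\sigma^2+|\omega-\omega'|^2)$, where $\omega,\omega'\in S^3$ are the angular variables. Let $K_p$ be the mean of $|x-y|^{-p}$ over $\omega'$. Clearly $d^2K_5\le K_3$. Since $S^3$ has dimension three,
\begin{equation}\label{K35}
(rs)^{3/2}K_3\asymp\log\frac1\sigma,\qquad (rs)^{3/2}d^2K_5\asymp1\qquad\text{for }\sigma\le\tfrac12 .
\end{equation}
We also use the classical formula for the stream function \cite[\S161]{Lamb}:
\begin{equation}\label{green}
r^{3/2}v(r,z)=\frac1{2\pi}\int_AG(\sigma)\,s^{3/2}\,ds\,dt,\qquad G(\sigma)=\int_0^\pi\frac{\cos\theta\,d\theta}{\sqrt{\sigma^2+2-2\cos\theta}} .
\end{equation}
Here $G(\sigma)$ is the Legendre function $Q_{1/2}(1+\sigma^2/2)$. Thus
\begin{equation}\label{legendre}
G(\sigma)=a(\sigma^2)\log\frac1\sigma+b(\sigma^2),\qquad a(0)=1,
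\end{equation}
where $a$ and $b$ are real analytic on $(-4,\infty)$.

\subsection{Summary of the continuation result in \cite{CWW}}

We use the analytic global bifurcation theory of Dancer \cite{Dancer} and of Buffoni and Toland \cite{BT}, in the following form \cite[Theorem 6.1]{CWW}.

\begin{theorem}\label{cont}
Let $X,Y$ be Banach spaces, let $U\subset X$ be open with $0\in\partial U$, and let $\mathcal F\colon U\times(0,\infty)\to Y$ be real analytic. Assume that $\mathcal F_u$ is Fredholm of index $0$ at each zero $(u,\lambda)$ of $\mathcal F$. Let
\[
\mathcal C_{loc}=\{(\tilde u(\lambda),\lambda):0<\lambda<\lambda_*\}
\]
be a continuous curve of zeros on which $\mathcal F_u$ is invertible, with $\tilde u(\lambda)\to0$ as $\lambda\to0$. Then $\mathcal C_{loc}$ is contained in a continuous curve of zeros $(u(s),\lambda(s))$, $0<s<\infty$, with the following properties.
\begin{itemize}
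\item[(i)] Let $N(s)=\|u(s)\|+\operatorname{dist}(u(s),\partial U)^{-1}+\lambda(s)+\lambda(s)^{-1}$. Either $N(s)\to\infty$ as $s\to\infty$, or there are $s_n\to\infty$ such that $N(s_n)$ is bounded and $u(s_n)$ has no convergent subsequence.
\item[(ii)] $(u(s),\lambda(s))\notin\mathcal C_{loc}$ for all large $s$.
\end{itemize}
\end{theorem}

\section{The cores of rings}\label{cores}

\subsection{Two inequalities for oblate sets}

We call a nonempty bounded open set $E\subset\R^5$ \emph{oblate} if $\overline E$ does not meet the axis and $E\cap\partial B_\rho$ is, for each $\rho$, a band $\{|z|<n(\rho)\}$, possibly empty.

\begin{lemma}\label{inner}
If $E_1\subset B_{\rho_0}$ and $E_2\subset\R^5\setminus B_{\rho_0}$ are oblate, then $\langle\mathcal Dv_{E_2}\rangle_{E_1}\ge\frac32v_{E_2}(0)$.
\end{lemma}

\begin{proof}
Let $p$ be the harmonic extension to $B_\rho$ of a smooth even function of $z$ on $\partial B_\rho$ which is nonincreasing in $|z|$. Then $X_0p$ is harmonic, vanishes on $\{x_1=0\}$ and on $\{z=0\}$, and is nonnegative on $Q\cap\partial B_\rho$. So $X_0p\ge0$ in $Q\cap B_\rho$, and $p$ is nonincreasing in $|z|$ on each smaller sphere. By approximation the same holds for the Poisson integral of the indicator of a band.

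By \eqref{kernel}, the function $\mathcal Dv_{E_2}$ is in $B_{\rho_0}$ a superposition of such Poisson integrals with positive weights. Its mean over a band is therefore at least its mean over the sphere containing that band. By harmonicity the latter equals $\mathcal Dv_{E_2}(0)=\frac32v_{E_2}(0)$.
\end{proof}

The next lemma is an inequality of Faber--Krahn type. The one dimensional step in its proof is a case of an inequality of Sz.-Nagy \cite{Nagy}.

\begin{lemma}\label{outer}
If $E$ is oblate and $f$ is a Lipschitz function which vanishes outside $E$, then
\[
\int f^2\le\frac{v_E(0)}{\sqrt6}\int|\nabla f|^2 .
\]
\end{lemma}

\begin{proof}
Let $\theta$ be the latitude on $S^4$. On functions of $\theta$ the Laplacian of $S^4$ is $\partial_\theta^2-3\tan\theta\,\partial_\theta$. The function $\phi=\tan^2\theta_0-\tan^2\theta$ is positive on the band $|\theta|<\theta_0$ and satisfies
\[
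-\Delta_{S^4}\phi=2(1+\tan^2\theta)\ge2\cot^2\theta_0\ \phi .
\]
So the first Dirichlet eigenvalue of this band is at least $2\cot^2\theta_0$. The band fills the fraction $\frac32\sin\theta_0-\frac12\sin^3\theta_0\ge\sin\theta_0$ of the sphere. For the band $E\cap\partial B_\rho$ we have $\sin\theta_0=n(\rho)/\rho$. As $|S^4|=8\pi^2/3$, this gives
\begin{equation}\label{v0}
v_E(0)\ge\frac13\int_0^\infty n(\rho)\,d\rho .
\end{equation}

Put $F(\rho)=\rho^2\|f(\rho\,\cdot)\|_{L^2(S^4)}$, so that $\int f^2=\int F^2d\rho$. We may assume that $\max F=1$. Let $\Lambda=\int|\nabla f|^2/\int f^2$. Along each ray,
\[
\int\rho^4f_\rho^2\,d\rho=\int\Big(\big(\partial_\rho(\rho^2f)\big)^2+2\rho^2f^2\Big)d\rho .
\]
We add the angular part of the gradient and use $2+2\cot^2\theta_0=2\rho^2/n^2$. This yields
\begin{equation}\label{oneD}
\Lambda\int F^2\,d\rho\ge\int\Big(F'^2+\frac{2F^2}{n^2}\Big)d\rho,
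\end{equation}
where the last term is read as $0$ when $n=0$. Let $\beta=(2\Lambda^3/27)^{1/2}$. By the inequality of arithmetic and geometric means,
\[
\frac{2F^2}{n^2}+\beta n\ge3\Big(\frac{\beta^2F^2}2\Big)^{1/3}=\Lambda F^{2/3}.
\]
The function $F$ rises from $0$ to $1$ and returns to $0$. So \eqref{oneD} implies
\[
\beta\int n\,d\rho\ge\int\Big(F'^2+\Lambda(F^{2/3}-F^2)\Big)d\rho\ge4\sqrt\Lambda\int_0^1\sqrt{t^{2/3}-t^2}\,dt=2\sqrt\Lambda .
\]
That is, $\Lambda\int n\,d\rho\ge3\sqrt6$. With \eqref{v0} we obtain $\Lambda\,v_E(0)\ge\sqrt6$.
\end{proof}

\subsection{Proof of Theorem \ref{shape}}

Suppose that the open set $\{h>0\}$ is not an interval. Then there is $\rho_0$ with $\tau(\rho_0,0)\le0$ which has points of this set on both sides. By Lemma \ref{oblate}, $\tau\le0$ on $\partial B_{\rho_0}$. So
\[
E_1=\Omega\cap B_{\rho_0},\qquad E_2=\Omega\setminus B_{\rho_0}
\]
are oblate sets, and each is a union of components of $\Omega$. Clearly $r<\rho_0$ on $E_1$. Also $r>\rho_0$ on $E_2$: otherwise the vertical segment from some point of $E_2$ to $\{z=0\}$, which lies in $\Omega$, would meet $\partial B_{\rho_0}$.

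We apply \eqref{B1} to $E_1$. Since $q$ is increasing, Lemma \ref{inner} gives
\begin{equation}\label{lower}
q(\rho_0)\ge\langle q\rangle_{E_1}\ge\langle\mathcal Dv_{E_2}\rangle_{E_1}\ge\frac32\,v_{E_2}(0).
\end{equation}

Now let $f=\tau\one_{E_2}$. Testing $-\Delta\tau=\one_\Omega$ with $f$ gives $\int|\nabla f|^2=\int f$. By Lemma \ref{outer},
\[
\Big(\int f\Big)^2\le|E_2|\int f^2\le|E_2|\,\frac{v_{E_2}(0)}{\sqrt6}\int f .
\]
By \eqref{kernel} we have $\mathcal Dv_{E_1}<0$ on $E_2$. So \eqref{B1}, applied to $E_2$, gives
\begin{equation}\label{upper}
q(\rho_0)\le\langle q\rangle_{E_2}\le\frac72\langle\tau\rangle_{E_2}\le\frac7{2\sqrt6}\,v_{E_2}(0).
\end{equation}
Since $7<3\sqrt6$, the inequalities \eqref{lower} and \eqref{upper} contradict each other. Hence $\{h>0\}$ is an interval $(r_-,r_+)$. We have $r_->0$ because $k>0$, and $\Omega\subset B_{r_+}$ by \eqref{segment}.

In each of the regions $\{0<r<r_-\}$ and $\{r>r_+\}$ the function $\tau$ is harmonic, nonpositive and nonconstant. So it is negative there, and $\tau_r(r_\pm,0)\ne0$ by Hopf's lemma. At every other zero of $\tau$ we have $z\ne0$, hence $\tau_z\ne0$. Thus $0$ is a regular value of $\tau$, and $\{\tau=0\}=\partial A$. Since $A$ is simply connected, $\partial A$ is a single $C^{1,\mu}$ Jordan curve.

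By Schauder theory, the potential of a $C^{j,\mu}$ domain, $j\ge1$, is $C^{j+1,\mu}$ up to the boundary from inside. The regular level set $\partial A$ is then $C^{j+1,\mu}$. By induction $\partial A$ and $\tau|_{\overline A}$ are $C^\infty$. \qed

\section{Asymptotic profile of a ring near its core}\label{profile}

Let $(\Omega_n,W_n,k_n)$ be a sequence in $\M$. By Theorem \ref{shape}, $\Omega_n\subset B_2$. We consider two cases, according to the behavior of the volume $|\Omega_n|$.

In both cases we use the following remark. Suppose that $\tau_n\to\tau$ locally uniformly, that $\one_{\{\tau_n>0\}}\to\chi$ weakly$^*$ in $L^\infty$, and that $-\Delta\tau=\chi$. Then
\begin{equation}\label{limit}
\chi=\one_{\{\tau>0\}}\quad\text{almost everywhere}.
\end{equation}
This is clear where $\tau\ne0$. On $\{\tau=0\}$ we have $\Delta\tau=0$ almost everywhere, because $\tau\in W^{2,p}_{loc}$.

\subsection{Cores whose volume is bounded below}

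\begin{proposition}\label{fat}
If $\inf|\Omega_n|>0$, then a subsequence converges either to $\mathcal H$ or to a ring in $\M$. In the second case $\partial A_n$ converges in $C^{1,3/4}$. In particular $\kappa_n$ is bounded.
\end{proposition}

\begin{proof}
The potentials $v_n$ are bounded in $C^{1,\mu}(\R^5)$ for all $\mu<1$. So $W_n$ and $k_n$ are bounded above, by \eqref{deftau}. Since $v_n\ge c|\Omega_n|$ on $B_2$, \eqref{B2} bounds $W_n$ from below. Along a subsequence, $v_n\to v$ in $C^{1,3/4}$, $W_n\to W>0$ and $k_n\to k$.

We apply \eqref{limit} off the axis. It shows that $\one_{\Omega_n}$ converges weakly$^*$ to the indicator of $\Omega=\{\tau>0\}$, and hence converges in $L^1$. So $(\Omega,W,k)$ is a ring, even in $z$.

If $k>0$, the sets $A_n$ stay in a compact subset of $\Pi$, and $0$ is a regular value of $\tau$ by Section \ref{cores}. Thus $\partial A_n\to\partial A$ in $C^{1,3/4}$, and the limit belongs to $\M$.

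If $k=0$, then $\Omega$ is a ball $B_R$ by Lemma \ref{planes}, and $\tau<0$ outside $\overline B_R$. It follows that $r_{-,n}\to0$ and $r_{+,n}\to R$. Hence $R=2$, and the limit is $\mathcal H$.
\end{proof}

\subsection{Cores of small volume}

A set of small volume could be a flat sheet, or could gather near the axis. The balancing formulas exclude these shapes. We identify $(r,z)$ with $r+iz$, and we denote the unit disc by $\D$.

\begin{proposition}\label{thin}
If $|\Omega_n|\to0$, then $\ve_n\to0$, and the boundary of $(A_n-1)/\ve_n$ converges to $\partial\D$ in $C^{1,3/4}$.
\end{proposition}

\begin{proof}
We may pass to subsequences, and we often omit the index $n$. Let $H=\sup h$. By \eqref{segment}, $\overline A$ contains a circular segment with radius at most $2$ and chord $2H$. Hence $H\to0$.

\medskip\noindent
{\bf Step 1.} We show that $\ve\to0$. Suppose instead that $\ve\ge\ve_0>0$. Then $v>W/2$ on the four dimensional annulus $\{z=0,\ |r-1|<\ve_0\}$. The integral of $|x-y|^{-3}$ over this annulus is bounded uniformly in $y$. Therefore $W\le C|\Omega|$, and \eqref{B2} gives
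\begin{equation}\label{energy}
\iint_{\Omega\times\Omega}\frac{dx\,dy}{|x-y|^3}\le C|\Omega|^2 .
\end{equation}

The probability measures $\one_\Omega\,dx/|\Omega|$ converge to an $O(4)$-invariant measure on $\{z=0\}$. It has finite Newtonian energy, by \eqref{energy}. So it is not concentrated at the origin, nor, by \eqref{K35}, on any other single orbit. Hence $|x|^2$ has positive mean and positive variance for this measure.

It follows that, for large $n$, the right side of \eqref{B4} is at least $c|\Omega|^2$. Also $11H^2\le7m$, so that $11|x|^2-7m\le11r^2$ on $\Omega$. Thus
\begin{equation}\label{big}
\int_\Omega r^2\tau\ge c|\Omega|^2 .
\end{equation}

We now estimate the same integral from above, using \eqref{B3} with $j=2$. For $x,y\in\Omega$,
\[
(r^2z-s^2t)(z-t)\le r^2(z-t)^2+4H|x-y|^2 .
\]
We claim that $r^2(z-t)^2K_5\le o(1)K_3$, uniformly on $\Omega\times\Omega$. There are three cases.
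\begin{itemize}
\item If $d\ge H^{1/2}$, then $r^2(z-t)^2\le16Hd^2$, and we use $d^2K_5\le K_3$.
\item If $r\le H^{1/4}$, then $r^2(z-t)^2\le H^{1/2}d^2$, and we conclude in the same way.
\item Otherwise $s\ge r/2$ and $\sigma\le2H^{1/4}$. Then $d^2K_5\le CK_3/\log\frac1H$ by \eqref{K35}.
\end{itemize}
With \eqref{energy} we obtain $\int_\Omega r^2\tau=o(|\Omega|^2)$, contrary to \eqref{big}.

\medskip\noindent
{\bf Step 2.} By Step 1, $A$ shrinks to the point $(1,0)$. Let $\delta^2$ be its area, so that $|\Omega|\asymp\delta^2$. Since
\[
|x|^2-|y|^2=(r+s)(r-s)+(z+t)(z-t),
\]
we have $(|x|^2-|y|^2)^2+(z-t)^2\ge d^2/2$ on $\Omega\times\Omega$ for large $n$. We add \eqref{B4} to the case $j=0$ of \eqref{B3} and use \eqref{K35}. This gives
\[
C\int_\Omega\tau\ge\iint_{\Omega\times\Omega}d^2K_5\,dx\,dy\ge c|\Omega|^2 .
\]
Hence $\max\tau\ge c\,\delta^2$.

\medskip\noindent
{\bf Step 3.} Let $p_n\in A_n$ be a maximum point of $\tau_n$, and put $T_n(\xi)=\delta_n^{-2}\tau_n(p_n+\delta_n\xi)$. On discs which exhaust $\R^2$,
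\[
-\Delta T_n-\frac{3\delta_n}r\,\partial_{\xi_1}T_n=\one_{\{T_n>0\}},\qquad T_n\le T_n(0),\qquad T_n(0)\ge c .
\]
By Harnack's inequality, $T_n(0)-T_n$ is locally bounded, uniformly in $n$. The set $\{T_n>0\}$ has area $1$, so $T_n\le0$ somewhere in $\D$. Therefore $T_n(0)$ is bounded too. Thus $T_n\to T$ in $C^{1,3/4}_{loc}(\R^2)$, and $T$ is bounded above. By \eqref{limit}, $-\Delta T=\one_B$, where $B=\{T>0\}$ contains $0$ and has area at most $1$.

We show that $B$ is bounded, arguing as in \cite{CL}. Let
\[
\Phi(\xi)=\frac1{2\pi}\int_B\log\frac{1+|\xi'|}{|\xi-\xi'|}\,d\xi' .
\]
Then $\Phi\ge-\log(1+|\xi|)$. So the harmonic function $T-\Phi$ is bounded above by $C+\log(1+|\xi|)$, and it is constant. Next, the integrand is at most $\log(2+|\xi|)+\log^+\frac1{|\xi-\xi'|}$. On a fixed bounded subset of $B$ of area $\frac34\operatorname{area}(B)$, it equals $-\log|\xi|+O(1)$ as $|\xi|\to\infty$. Hence $\Phi\to-\infty$ at infinity, and $B$ is bounded.

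Now $T$ differs from the Newtonian potential of $B$ by a constant, so $B$ is a disc by Lemma \ref{planes}. In particular $\nabla T\ne0$ on $\partial B$, and $T<0$ outside $\overline B$. By Theorem \ref{shape} the set $\{T_n>0\}$ is connected. It contains $0$, and for large $n$ it cannot cross a circle slightly larger than $\partial B$. Its boundary therefore converges to $\partial B$ in $C^{1,3/4}$. A translation and a dilation give the statement.
\end{proof}

\section{Uniqueness of rings with thin cores}\label{last}

\subsection{Parametrization of rings by conformal maps}

We describe the free boundary by a conformal map, as is usual for planar vortex patches \cite{Burbea}. Let $\mathcal X$ be the real Banach space of functions $f\in C^{1,1/2}(\overline\D)$ which are holomorphic in $\D$ and satisfy
\[
f(\bar\zeta)=\overline{f(\zeta)},\qquad f(0)=0,\qquad f(1)+f(-1)=0 .
\]
Let $\mathcal Y$ be the space of real functions in $C^{1,1/2}(\partial\D)$ which are invariant under $\zeta\mapsto\bar\zeta$. Let $U\subset\mathcal X\times\R$ be the open set of pairs $(f,W)$ such that $W>0$, $f(1)>0$, and $f$ is injective on $\overline\D$, with $f'\ne0$ and $\operatorname{Re}f>-1$ there.

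Given $(f,W)\in U$ and $\lambda>0$, set $A=1+f(\D)$ and $k=W^2/\lambda$. Define $v$ and $\tau$ from these data by the formulas in \eqref{deftau}, and put
\[
\mathcal F(f,W,\lambda)=(r^{3/2}\tau)\circ(1+f)\big|_{\partial\D}\in\mathcal Y .
\]

Suppose that $\mathcal F=0$. Then $\tau$ vanishes on $\partial\Omega$. It is superharmonic inside $\Omega$, harmonic outside, and negative near the axis and near infinity. So $\Omega=\{\tau>0\}$, and we have a ring in $\M$ with $\kappa=1/\lambda$. Conversely, by Theorem \ref{shape} and the Riemann mapping theorem, each ring in $\M$ comes from exactly one zero of $\mathcal F$.

When Jordan curves converge in $C^{1,3/4}$, their normalized conformal maps are bounded in $C^{1,3/4}(\overline\D)$, by the Kellogg--Warschawski estimate. They also converge locally uniformly, by Carath\'eodory's theorem (see \cite{Pom}). Hence they converge in $C^{1,1/2}(\overline\D)$. So the convergence of curves in Propositions \ref{fat} and \ref{thin} implies convergence in $\mathcal X$.

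\begin{lemma}\label{analytic}
Let $f_0\in C^{1,1/2}(\overline\D;\R^2)$ be bi-Lipschitz. Let
\[
K(p,p',\ve)=a_1(p,p',\ve)\log|p-p'|^2+b_1(p,p',\ve),
\]
where $a_1$ and $b_1$ are real analytic near $f_0(\overline\D)\times f_0(\overline\D)\times\{0\}$. Then the map
\[
(f,\ve)\longmapsto\int_\D K\big(f(\cdot),f(\zeta'),\ve\big)\det Df(\zeta')\,d\zeta'\in C^{1,1/2}(\overline\D)
\]
is real analytic near $(f_0,0)$ in $C^{1,1/2}(\overline\D;\R^2)\times\R$.
\end{lemma}

\begin{proof}
Let $f=(f_1,f_2)$ take values in $\mathbb C^2$ and be close to $f_0$, and let $\ve\in\mathbb C$ be small. Then
\[
\operatorname{Re}\sum_i\big(f_i(\zeta)-f_i(\zeta')\big)^2\ge c|\zeta-\zeta'|^2 .
\]
So, for each $\zeta$, the integral extends to a holomorphic function of $(f,\ve)$. Its gradient in $\zeta$ is
\[
Df(\zeta)^T\int_\D J(\zeta,\zeta')\det Df(\zeta')\,d\zeta',\qquad J=(\nabla_pK)\big(f(\zeta),f(\zeta'),\ve\big).
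\]
We have $|J|\le C|\zeta-\zeta'|^{-1}$ and $|\nabla_\zeta J|\le C|\zeta-\zeta'|^{-2}$. Hence the last integral is bounded and log-Lipschitz in $\zeta$, uniformly in $(f,\ve)$. The extended map is thus bounded with values in $C^{1,1/2}$, and it is holomorphic after evaluation at each point. By Cauchy's formula it is holomorphic.
\end{proof}

\begin{lemma}\label{fredholm}
The map $\mathcal F$ is real analytic. At each zero of $\mathcal F$, its derivative with respect to $(f,W)$ is Fredholm of index $0$.
\end{lemma}

\begin{proof}
Analyticity follows from \eqref{green}, \eqref{legendre} and Lemma \ref{analytic}. At a zero, $f$ is smooth by Theorem \ref{shape}. A variation $\dot f$ displaces $\partial A$ in the outward normal direction by
\[
\nu=|f'|\operatorname{Re}\big(\dot f/(\zeta f')\big).
\]
The corresponding variation of $\mathcal F$ is
\[
-r^{3/2}|\nabla\tau|\,\nu+\frac1{2\pi}\int_{\partial A}G(\sigma)\,s^{3/2}\,\nu\,d\ell .
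\]
The coefficient in the first term is smooth and does not vanish, by Theorem \ref{shape}. The second term is a single layer potential on a smooth curve, so it is a compact operator on $\mathcal Y$.

If the condition $\dot f(1)+\dot f(-1)=0$ is dropped, then $\dot f\mapsto\nu$ is an isomorphism onto $\mathcal Y$, by the Schwarz formula and Privalov's theorem. That condition lowers the index by one, and the variable $W$ raises it by one.
\end{proof}

We now solve $\mathcal F=0$ near small discs. The existence part of the next proposition is Fraenkel's result \cite{F1}. We need uniqueness and nondegeneracy as well. Write
\[
f=\ve(\zeta+w),\qquad \ve=f(1),\qquad w\in\mathcal X_0:=\{w\in\mathcal X:w(1)=0\},\qquad L=\log\frac1\ve .
\]

\begin{proposition}\label{local}
There is a smooth curve of zeros of $\mathcal F$, parametrized by $\ve\in(0,\ve_0)$, which contains every zero with $\ve$ and $\|w\|$ sufficiently small. Along this curve $w=O(\ve)$ and
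\begin{equation}\label{kelvin}
W=\ve^2\Big(\frac L4+O(1)\Big),\qquad k=\ve^2\Big(\frac{3L}8+O(1)\Big).
\end{equation}
Moreover $d\lambda/d\ve>0$, and the derivative of $\mathcal F$ with respect to $(f,W)$ is invertible.
\end{proposition}

\begin{proof}
{\bf Step 1.} We rescale the equation. Let $B$ be the image of $\D$ under $\xi=\zeta+w(\zeta)$. For the points $1+\ve\xi$ and $1+\ve\xi'$ we have $\sigma=\ve\tilde\sigma$, where
\[
\tilde\sigma^2=\frac{|\xi-\xi'|^2}{(1+\ve\xi_1)(1+\ve\xi_1')}.
\]
By \eqref{green} and \eqref{legendre}, as a function of $\zeta\in\partial\D$,
\[
\ve^{-2}(r^{3/2}v)(1+\ve\xi)=L\,M(\ve,w)+P(\ve,w)+\ve^2L\,R(\ve,w).
\]
Here $M$, $P$ and $R$ are the integrals over $B$, with respect to $\frac1{2\pi}(1+\ve\xi_1')^{3/2}d\xi'$, of
\[
1,\qquad b(\ve^2\tilde\sigma^2)-a(\ve^2\tilde\sigma^2)\log\tilde\sigma,\qquad \ve^{-2}\big(a(\ve^2\tilde\sigma^2)-1\big)
\]
respectively. They are analytic in $(\ve,w)$ near $(0,0)$, by Lemma \ref{analytic}. The term $M$ does not depend on $\zeta$, and $M(0,0)=\frac12$.

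The remaining part of $r^{3/2}\tau$ is $-V(r)$, where $V=\frac W2r^{3/2}+kr^{-1/2}$. We can write
\[
V(1+t)=V(1)V_0(t)+V'(1)V_1(t),
\]
with fixed analytic functions $V_0=1+O(t^2)$ and $V_1=t+O(t^2)$. Note that
\begin{equation}\label{Wk}
W=\tfrac12V(1)+V'(1),\qquad k=\tfrac34V(1)-\tfrac12V'(1).
\end{equation}
We replace $(W,k)$ by the unknown $\beta=(\beta_0,\beta_1)$ defined by
\begin{equation}\label{beta}
V(1)=\ve^2\big(L\,M(\ve,w)+\beta_0\big),\qquad V'(1)=\ve\beta_1 .
\end{equation}
Then $\ve^{-2}\mathcal F=\mathcal G(w,\beta;\ve,\ve^2L)$, where
\[
\mathcal G(w,\beta;\ve,\eta)=P+\eta R-\beta_0V_0(\ve\xi_1)-\beta_1\frac{V_1(\ve\xi_1)}\ve-\eta M\,\frac{V_0(\ve\xi_1)-1}{\ve^2}.
\]
The map $\mathcal G$ is analytic for small $(w,\ve,\eta)$, and it is affine in $\beta$.

\medskip\noindent
{\bf Step 2.} We solve $\mathcal G=0$. For $\ve=\eta=0$,
\[
\mathcal G=\frac1{2\pi}\int_B\big(b(0)-\log|\xi-\xi'|\big)\,d\xi'-\beta_0-\beta_1\xi_1 .
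\]
This vanishes at $w=0$, $\beta=\beta^*:=(b(0)/2,0)$.

Let $\zeta=e^{i\theta}$. The map $\dot w\mapsto\nu=\operatorname{Re}(\dot w/\zeta)$ identifies $\mathcal X_0$ with the space of $\nu\in\mathcal Y$ which vanish at $\theta=0$ and $\theta=\pi$. If $\nu=\sum_{j\ge0}\nu_j\cos j\theta$, the derivative of $\mathcal G$ with respect to $(w,\beta)$ at $(0,\beta^*;0,0)$ is
\[
(\nu,\dot\beta)\longmapsto\Big(b(0)-\frac12\Big)\nu_0-\dot\beta_0-\dot\beta_1\cos\theta-\frac12\sum_{j\ge2}\Big(1-\frac1j\Big)\nu_j\cos j\theta .
\]
This is $-\nu/2$ plus a compact operator. There are two constraints on $\nu$ and two additional variables, so the index is $0$. An element of the kernel has $\nu=\nu_0+\nu_1\cos\theta$. The constraints force $\nu=0$, and then $\dot\beta=0$. So the derivative is invertible.

By the implicit function theorem, $\mathcal G=0$ has a unique solution $(w,\beta)$ near $(0,\beta^*)$, and it is analytic in $(\ve,\eta)$. Setting $\eta=\ve^2L$ gives our curve.

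Now consider any zero of $\mathcal F$ with $\ve$ and $w$ small. Evaluating $\mathcal G=0$ at $\zeta=\pm1$ gives a linear system for $\beta$ which is close to $\beta_0\pm\beta_1=b(0)/2$. So $\beta$ is close to $\beta^*$, and the zero lies on the curve.

\medskip\noindent
{\bf Step 3.} Along the curve $w$, $\beta-\beta^*$ and $M-\frac12$ are $O(\ve)$, and they remain so after applying $\ve\frac d{d\ve}$. Hence \eqref{Wk} and \eqref{beta} give \eqref{kelvin}, with error terms which remain $O(1)$ after applying $\ve\frac d{d\ve}$. In particular $W,k>0$ for small $\ve$, and $\lambda=W^2/k$ satisfies
\begin{equation}\label{lambda}
\lambda=\frac{\ve^2L}6\Big(1+O\Big(\frac1L\Big)\Big),\qquad \ve\frac d{d\ve}\log\lambda=2+O\Big(\frac1L\Big)>0 .
\end{equation}

The change of variables $(\ve,w,\beta)\mapsto(f,W,\lambda)$ is a local diffeomorphism along the curve. By Step 2, the full derivative of $\mathcal F$ is therefore onto, and its kernel is spanned by the tangent to the curve. By \eqref{lambda} this tangent has a nonzero $\lambda$ component. So the derivative at fixed $\lambda$ is invertible.
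\end{proof}

\subsection{Conclusion of the proofs}

Propositions \ref{thin} and \ref{local} show that every sequence in $\M$ with $|\Omega_n|\to0$ eventually lies on the curve just constructed, with $\ve_n\to0$. Combining this with \eqref{lambda} and Proposition \ref{fat}, we find that
\begin{equation}\label{equiv}
|\Omega_n|\to0\quad\Longleftrightarrow\quad\kappa_n\to\infty .
\end{equation}

\begin{proof}[Proof of Theorem \ref{unique}]
By \eqref{equiv}, every ring in $\M$ with sufficiently large $\kappa$ lies on the curve of Proposition \ref{local}. Along this curve $\kappa=1/\lambda$ is a strictly decreasing continuous function of $\ve$, and it tends to $\infty$ as $\ve\to0$. This proves existence and uniqueness. The asymptotic statements follow from \eqref{lambda} and $w=O(\ve)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{proper}]
If $\kappa_n$ is bounded, then $\inf|\Omega_n|>0$ by \eqref{equiv}, and Proposition \ref{fat} applies to every subsequence. If $\kappa_n$ is also bounded away from $0$, the limit belongs to $\M$. If $\kappa_n\to0$, the only possible limit is $\mathcal H$.
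\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The preceding proof gives convergence of the boundaries in $C^{1,3/4}$. So the zeros of $\mathcal F$ for which $\lambda$ lies in a given compact subset of $(0,\infty)$ form a compact subset of $U\times(0,\infty)$.

Let $\mathcal C_{loc}$ be the part of the curve of Proposition \ref{local} on which $\lambda<1/\kappa_0$. It is a graph over $\lambda$, and $(f,W)\to0\in\partial U$ as $\lambda\to0$. By Lemma \ref{fredholm} and Proposition \ref{local} we may apply Theorem \ref{cont}, with $u=(f,W)$.

Compactness excludes the second alternative in (i), so $N(s)\to\infty$. By compactness again, $\lambda(s)$ eventually leaves every compact subset of $(0,\infty)$. Being continuous, it tends either to $0$ or to $\infty$. If $\lambda(s)\to0$, then Theorem \ref{unique} places $(u(s),\lambda(s))$ on $\mathcal C_{loc}$ for all large $s$, contrary to (ii). Hence $\lambda(s)\to\infty$. That is, $\kappa\to0$, and the rings converge to $\mathcal H$ by Theorem \ref{proper}.

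To define $\gamma$, follow $\mathcal C_{loc}$ from $\lambda=0$ up to one of its points, follow the global curve from there on, and add the endpoint $\mathcal H$. Along $\gamma$ the pair $(\kappa,\alpha)$ varies continuously from $(\infty,0)$ to $(0,\sqrt2)$. So each of the two parameters takes all intermediate values.
\end{proof}

\end{document}
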